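# The polynomial first integrals of the incompressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all conserved quantities of the incompressible Euler equations that are continuous polynomials in the velocity field. The result holds in every dimension $n\ge3$, on $\mathbb R^n$ and on every closed oriented real-analytic Riemannian manifold. No locality is assumed, and the kernels may be arbitrary distributions. The algebra of these integrals is freely generated by the energy, the momenta of Killing fields, and the helicity ($n$ odd) or the enstrophies ($n$ even). In particular, three-dimensional Euler flow has no additional real-analytic first integral, local or nonlocal.

## 1. Introduction

Let $(M,g)$ be Euclidean $\mathbb R^n$ or a closed connected oriented real-analytic Riemannian manifold, with $n\ge 3$ and volume form $\mu$. For a compactly supported smooth 1-form $m$, let
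$$u=\Pi m=m^\sharp-\nabla\Delta^{-1}\operatorname{div}m^\sharp .$$
This identifies 1-forms modulo exact forms with velocity fields. These are all smooth divergence-free fields if $M$ is closed, and the decaying ones with compactly supported vorticity if $M=\mathbb R^n$. The Euler equations read $\partial_tm=-\mathcal L_{\Pi m}m$ modulo exact forms.

A *polynomial functional* is a finite sum of terms $\Phi(m,\dots,m)/p!$. Here the *kernel* $\Phi$ is any symmetric distribution on $M^p$ that vanishes when one argument is exact. On a flat torus these terms are the sums
$$\sum a_{k_1\dots k_p}\bigl(\hat u(k_1),\dots,\hat u(k_p)\bigr)$$
with arbitrary multilinear coefficients of polynomial growth. A functional $F$ is a *first integral* if
$$dF(m)[\mathcal L_{\Pi m}m]=0\quad\text{for all }m. \tag{1}$$

The classical first integrals [AK, KC] are:

- the energy $E=\frac12\int|u|^2\mu$;
- the momenta $P_a=\int m(\xi_a)\,\mu$, where $\xi_1,\dots,\xi_\kappa$ is a basis of the Killing fields;
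- for $n=2q+1$, the helicity $C_{q+1}=\int m\wedge(dm)^q$;
- for $n=2q$, the enstrophies $C_{jq}=\int\bigl((dm)^q/\mu\bigr)^j\mu$, $j\ge2$.

The subscript of $C_r$ is its degree.

**Theorem 1.** *The algebra of polynomial first integrals is the free commutative algebra on $E$, the $P_a$ and the $C_r$.*

Call $F$ *real-analytic* if it is so on every finite-dimensional subspace and its homogeneous Taylor terms at $0$ are polynomial functionals.

**Corollary 2.** *Every Taylor term of a real-analytic first integral $F$ is a polynomial in the classical integrals. If $n$ is odd and $H$ is the helicity, then*
$$dF\wedge dE\wedge dH\wedge dP_1\wedge\dots\wedge dP_\kappa=0 .$$

*Proof.* Replacing $m$ by $sm$ in (1) and expanding in $s$ shows that each Taylor term is a first integral. On any finite-dimensional subspace the displayed form therefore vanishes near $0$, hence everywhere. ∎

### Previous results

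Olver [O] conjectured in 1982 that the Euler equations have no further conservation laws. Arnold and Khesin [AK, §I.9] conjectured that there are no further integral invariants. Two kinds of results were known.

*Local densities in flat three-space.* Serre [Se] classified conserved densities depending on $u$ and $\nabla u$. Cheviakov and Oberlack [CO] treated multipliers of order at most two. Shevyakov [Sh] recently classified local conservation laws of every finite order.

*Casimirs in dimension three.* Enciso, Peralta-Salas and Torres de Lizaur [EPT], following Kudryavtseva, showed that a functional invariant under all volume-preserving diffeomorphisms is a function of helicity, provided its derivative has a continuous kernel. Khesin, Peralta-Salas and Yang [KPY] proved this for smooth fields. As [EPT] stresses, this does not exclude other integrals of the Euler equations.

Theorem 1 removes locality, assumes invariance only under the Euler flow, and imposes no regularity on the kernels. To my knowledge it is new already on $\mathbb T^3$ and $\mathbb R^3$. It also covers curved spaces and all higher dimensions.

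Some hypothesis on $F$ is necessary, since KAM theory gives additional discontinuous integrals [KKP]. We do not treat $n=2$, nor the non-analytic dependence on $u$ allowed in [Sh, EPT, KPY].

### Method

We follow the computation by Etingof and Schedler [ES] of Poisson traces on symmetric powers of a symplectic variety. They view a polynomial invariant as a distribution on a power of the space. Its singular support lies in the conormal bundles of the diagonals, and the contribution of each diagonal is found by putting one generic argument in Darboux form. Sections 5 and 6 carry out these steps for fluids.

The new difficulty is that (1) expresses invariance under a single flow. We replace the missing symmetry by the potential flows that distant vortices induce near a given point. Sections 2–4 show that these flows and their time derivatives behave as free variables. The use of derivations to prove freeness is inspired by [ESS].

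## 2. The Green kernel

For $x\in M$, let $\mathfrak g_x$ be the Lie algebra of formal divergence-free vector fields at $x$. It contains the space $L_x$ of gradients of formal harmonic functions and the finite-dimensional algebra $\mathfrak k_x$ of formal Killing fields. We have $[\mathfrak k_x,L_x]\subset L_x$. Every homogeneous harmonic polynomial on $T_xM$ is the leading term of a formal harmonic function.

Let $V_x$ and $L_x^*$ be the spaces of linear functionals on $\mathfrak g_x$ and $L_x$ that depend on a finite jet. An element of $V_x$ is a distributional 1-form supported at $x$, modulo exact ones.

Let $G(x,y)$ be the kernel of $\Pi$ off the diagonal. It is symmetric, analytic and invariant under isometries. For $\lambda\in V_x$, the field $G\lambda$ is a harmonic gradient on $M\setminus x$ that depends only on $\lambda|_{L_x}$. We also regard $G$ as a bilinear form on $V_x\times V_y$.

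**Lemma 3.**

(a) *Let $x_1,\dots,x_k,y$ be distinct and $\lambda_i\in L_{x_i}^*$. If the Taylor series of $\sum G\lambda_i$ at $y$ lies in $\mathfrak k_y$, then all $\lambda_i=0$. In particular, for $x\ne y$, the form $G$ on $V_x\times V_y$ has infinite rank, and $GV_x$ is dense in $L_y$.*

(b) *Let $x\neq y$, $\xi\in\mathfrak k_x$, $\eta\in\mathfrak k_y$ and $c\in\mathbb R$. If $(\mathrm{ad}_\xi\otimes1+1\otimes\mathrm{ad}_\eta-c)G$ has finite rank, then $\xi$ and $\eta$ are Taylor series of the same global Killing field.*

*Proof.* (a) Represent the $\lambda_i$ by distributions and write $\sum G\lambda_i=-\nabla\varphi$, where $\Delta\varphi=\sum\operatorname{div}\lambda_i$. By analyticity, $\operatorname{Hess}\varphi=0$ away from the $x_i$. Thus $\varphi$ is bounded on a punctured neighbourhood of $x_i$ and extends harmonically across $x_i$. As a distribution, $\varphi$ differs from this extension by some $\tau_i$ supported at $x_i$. Hence $\operatorname{div}\lambda_i=\Delta\tau_i$, and $\lambda_i$ kills $L_{x_i}$.

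(b) First, if $0\ne\delta\in\mathfrak k_y$, then $\mathrm{ad}_\delta-c$ has infinite rank on $L_y$, for any $c$. To see this, apply $\delta-c$ to a complex harmonic function with leading term $(\zeta\cdot z)^k$, where $z$ is a normal coordinate and $\zeta\cdot\zeta=0$. If $\delta(y)\neq0$, the leading term of the result is $k(\delta(y)\cdot\zeta)(\zeta\cdot z)^{k-1}$. Otherwise $\delta$ has a nonzero skew linear part $\Omega$, and the leading term is $(k\,\zeta\cdot\Omega z-c\,\zeta\cdot z)(\zeta\cdot z)^{k-1}$. For every $k\ge1$ this is nonzero for a suitable $\zeta$.

By hypothesis, for $\lambda$ in a subspace $V'\subset V_x$ of finite codimension,
$$[\eta,G\lambda]=G(c\lambda-\lambda\circ\mathrm{ad}_\xi)\quad\text{at }y .$$
On an analytic Riemannian manifold, formal Killing fields converge and continue along every path [N]. The identity persists along paths avoiding $x$, and its right side is single-valued. So the difference of two branches of $\eta$ at $y$ commutes with $GV'$. By (a) and the first paragraph, this difference is zero. Thus $\eta$ is a global Killing field, and it preserves $G$.

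Subtracting this field, we may assume $\eta=0$. Then $\mathrm{ad}_\xi-c$ has finite rank on $L_x$, so $\xi=0$. ∎

## 3. Rigidity of potential flows

Fix a point and omit it from the notation. A map on $L$ is *homogeneous polynomial of degree $p$* if each Taylor coefficient of its value is such a polynomial in finitely many Taylor coefficients of its argument.

**Proposition 4.** *Let $K:L\to\mathfrak g$ be homogeneous polynomial, with $[v,K(v)]\in L+\mathfrak k$ for all $v\in L$. Then $K(v)=c(v)v+\xi(v)$ for polynomial maps $c:L\to\mathbb R$ and $\xi:L\to\mathfrak k$.*

The map $K$ need not be a differential operator, so we first filter such maps by their degree of nonlocality.

### The filtration

Let $\mathcal O=\mathbb R[[x_1,\dots,x_n]]$, and let $\mathcal D$ be its ring of differential operators. Write $v=\nabla\varphi$ with $\Delta\varphi=0$. The module $\mathcal M=\mathcal D/\mathcal D\Delta$ is $\mathcal O$-free on the derivatives $\varphi_\alpha=\partial^\alpha\varphi$ with $\alpha_n\le1$. Their values $\varphi_\alpha(0)$ are free coordinates on formal harmonic functions.

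Let $\mathcal P_p$ be the $\mathcal D$-module of power series in $x$ whose coefficients are homogeneous polynomials of degree $p$ in the $\varphi_\alpha(0)$. Call an element *constant* if it is independent of $x$. We have $\varphi_\alpha(x)\equiv\varphi_\alpha(0)$ modulo $(x)$. So every element of $\mathcal P_p$ is uniquely a possibly infinite $\mathcal O$-linear combination of monomials $\varphi_{\alpha_1}\cdots\varphi_{\alpha_p}$, with coefficients tending to zero $(x)$-adically.

Let $\mathcal P_p^k$ consist of the elements for which there is an $N$ such that each monomial occurring has at most $k$ factors of order greater than $N$. These are $\mathcal D$-submodules, with $\mathcal P_p^{-1}=0$ and $\mathcal P_p^p=\mathcal P_p$. Put $\mathcal N_k=\mathcal P_k/\mathcal P_k^{k-1}$. Multiplication gives an isomorphism of $\mathcal D$-modules
$$\mathcal N_k\otimes_{\mathcal O}\operatorname{Sym}^e_{\mathcal O}\mathcal M\;\cong\;\mathcal P_{k+e}^k/\mathcal P_{k+e}^{k-1}. \tag{2}$$
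Indeed, for large $N$, a monomial with exactly $k$ factors of order greater than $N$ splits uniquely into its high and low factors, and only finitely many low parts are possible.

We use tensor fields with coefficients in these modules. The following facts hold.

**(S1)** *If $e\ge1$, then $d$ is injective on the module (2), and every closed 1-form with coefficients in it is exact.*

**(S2)** *If $e\ge2$, every closed and coclosed 1-form with coefficients in (2) is zero.*

To prove them, filter (2) by the total order of the $e$ factors from $\mathcal M$. In an orthonormal frame, the associated graded space is $\mathcal N_k\otimes_{\mathbb R}R_e^{S_e}$, where
$$R_e=\mathbb R[\zeta_1,\dots,\zeta_e]/(\zeta_1\cdot\zeta_1,\dots,\zeta_e\cdot\zeta_e)$$
and each $\zeta_i$ has $n$ components. Differentiation acts as multiplication by $\sigma=\zeta_1+\dots+\zeta_e$.

Since $n\ge3$, the ring $R_e$ is a domain. It is free over the polynomial ring in the first $n-1$ components of the $\zeta_i$. Hence the first two components of $\sigma$ form a regular sequence, and $\sigma\wedge\alpha=0$ implies $\alpha=\sigma f$ for a unique $f$. Induction on the order gives (S1). If also $\sigma\cdot\alpha=0$, then $(\sigma\cdot\sigma)f=0$. Since $\sigma\cdot\sigma\ne0$ for $e\geq2$, this gives (S2).

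Applying (S1) successively to the graded pieces of $\mathcal P_p^{p-1}$ gives:

**(S3)** *A constant in $\mathcal P_p^{p-1}$ is zero. Every $c\in\mathcal N_p$ with $dc=0$ is represented by a constant.*

### Proof of Proposition 4

Let $K$ have degree $p$. If $K$ has coefficients in $\mathcal P_p^k$, then $[v,K]$ has coefficients in $\mathcal P_{p+1}^k$.

*Step 1: $[v,K]$ is $L$-valued.* Let the $\eta_b$ be a basis of a complement to $\mathfrak k\cap L$ in $\mathfrak k$. Then $d[v,K]^\flat=\sum c_b\,d\eta_b^\flat$ with constants $c_b\in\mathcal P_{p+1}$. The forms $d\eta_b^\flat$ are linearly independent over $\mathbb R$. Since $\mathcal O$ is a simple $\mathcal D$-module with endomorphism ring $\mathbb R$, there are differential operators $T_b$ with $T_b(d\eta_{b'}^\flat)=\delta_{bb'}$. Thus $c_b\in\mathcal P_{p+1}^p$, and $c_b=0$ by (S3).

*Step 2: removing the Killing part.* We have
$$[v,K]^\flat=(\mathcal L_Kg)(v,\cdot)-d(K\varphi).$$
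Let $\bar K$ be the class of $K$ with coefficients in $\mathcal N_p$, and let $S=\mathcal L_{\bar K}g$. Then $S(v,\cdot)$ is a closed 1-form with coefficients in $\mathcal N_p\otimes\mathcal M$. Taking symbols gives $\zeta\wedge S\zeta=0$ on the null cone, so $S$ is a multiple of $g$. Its trace is $2\operatorname{div}\bar K=0$, so $S=0$.

The Killing equations express second derivatives through lower ones. They therefore define a $\mathcal D$-module that is finitely generated over $\mathcal O$. Any such module is a direct sum of copies of $\mathcal O$ [K, Prop. 8.9]. Consequently $\bar K$ is a combination of elements of $\mathfrak k$ with coefficients in $\mathcal N_p$ killed by $d$.

By (S3), after subtracting a $\mathfrak k$-valued polynomial we may assume that $K$ has coefficients in $\mathcal P_p^{p-1}$. The bracket $[v,K]$ is still $L$-valued, and now has coefficients in $\mathcal P_{p+1}^{p-1}$. By (S2), $[v,K]=0$.

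*Step 3: the centralizer.* Suppose $K\ne0$. Let $\bar K$ now be its leading class in (2), a polynomial in finitely many $\varphi_\alpha$ with coefficients in $\mathcal N_k$. Let $j$ be the highest order of a variable occurring in it. If $j\ge2$, the terms of $[v,\bar K]$ containing variables of order $j+1$ have symbol
$$(v\cdot\zeta)\sum_{|\alpha|=j}\frac{\partial\bar K}{\partial\varphi_\alpha}\zeta^\alpha\neq0 .$$
Hence $\bar K$ depends only on $\varphi$ and $v$.

The Hessian $a$ of $\varphi$ is a free traceless symmetric matrix. The terms of $[v,\bar K]=0$ containing it give $(\partial_v\bar K)(av)=a\bar K$. Such matrices generate $\mathfrak{sl}_n$, so $\bar K$ is an $SL_n$-equivariant polynomial function of $v$. Therefore $\bar K=cv$ with $c\in\mathcal N_k[\varphi]$. The remaining equation is
$$|v|^2\,\partial_\varphi c+(dc)(v)=0,$$
where $d$ acts on coefficients. Comparing degrees in $v$ gives $c\in\mathcal N_k$ and $dc=0$. In particular $k=p-1$.

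Lift $c$ to a constant by (S3). Then $K-cv$ commutes with $v$ and has coefficients in $\mathcal P_p^{p-2}$, so it vanishes by what was just shown. Restricting to $\varphi(0)=0$ finishes the proof. ∎

## 4. Kernels off the diagonals

### The differential algebra

Let $\Sigma\subset M$ be finite and $Y=M\setminus\Sigma$. An element of $A_t(Y)$ assigns to each $t$-element subset $\{y_1,\dots,y_t\}\subset Y$ a multilinear form on $V_{y_1}\times\dots\times V_{y_t}$. No continuity in the points is required. The product
$$(QQ')(S)=\sum_{S=S_1\sqcup S_2}Q(S_1)\,Q'(S_2)$$
makes $A=\bigoplus_tA_t(Y)$ a commutative graded algebra. It is the product rule for kernels of polynomial functionals.

For $w\in\mathfrak g_y$ and $\lambda\in V_y$, put $w\cdot\lambda=\lambda\circ\mathrm{ad}_w$. The Euler dynamics without self-interaction is the derivation
$$(DQ)(\lambda_0,\dots,\lambda_t)=\sum_{a\ne b}Q\bigl((G\lambda_a)\cdot\lambda_b,\ (\lambda_c)_{c\ne a,b}\bigr). \tag{3}$$
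The algebra contains $E(\lambda,\nu)=G(\lambda,\nu)$ and $P_a(\lambda)=\lambda(\xi_a)$. We have $DE=0$ by antisymmetry of the bracket, and $DP_a=0$ by invariance of $G$. Each $\lambda\in\bigoplus_{x\in\Sigma}L_x^*$ also gives an element $\ell_\lambda=G(\lambda,\cdot)\in A_1$.

A linear map $K:V_x\to A$ will be called an $A$-valued field at $x$, and its values written $\lambda(K)$. For $x\notin Y$, the *induced flow* $v_x$ is defined by $\lambda(v_x)=\ell_\lambda$. It is $L_x$-valued, meaning that it is killed by every $\lambda$ annihilating $L_x$.

For $x\in Y$, define the $A(Y\setminus x)$-valued field $\partial_xQ$ by $\lambda(\partial_xQ)=Q(\lambda,\dots)$. We restrict elements from $Y$ to subsets without changing notation. The operator $\partial_x$ obeys the Leibniz rule, and
$$\partial_xE=v_x,\qquad \partial_xP_a=\xi_a,\qquad\partial_x\ell_\lambda=G\lambda .$$
Separate the terms of (3) according to whether $x$ is the point $b$, the point $a$, or neither. This gives
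$$\partial_xDQ=(D+\mathrm{ad}_{v_x})\,\partial_xQ+(\text{an $L_x$-valued field}). \tag{4}$$

A *window* $w$ is a finite subset of $Y$ with a finite-dimensional subspace of $V_y$ at each of its points. Restriction gives a finite-dimensional quotient algebra $A_w$, and $A$ is, degree by degree, the inverse limit of these algebras.

A homogeneous element lies in a finitely generated homogeneous ideal if and only if it does so on every window. Indeed, the possible coefficient tuples form a directed inverse system of nonempty finite-dimensional affine spaces, and such a system has nonempty limit.

### The structure theorem

Let $\Lambda\subset\bigoplus_{x\in\Sigma}L_x^*$ be a subspace with basis $(\lambda_\alpha)$. Put $\ell_\alpha^{(j)}=D^j\ell_{\lambda_\alpha}$. Let $(h_i)$ be the list consisting of $E$, the $P_a$ and all $\ell_\alpha^{(j)}$. Let $J$ be the ideal they generate, which is $D$-stable. We use the same letter for the ideal they generate after any restriction.

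**Theorem 5.** *For all $\Sigma$, $\Lambda$ and $t$:*

**(R$_t$)** *If $\sum_{|\beta|=r}f_\beta h^\beta\in J^{r+1}$ is a homogeneous relation of degree at most $t$, then all $f_\beta\in J$.*

**(I$_t$)** *If $Q$ is homogeneous, $1\le\deg Q\le t$ and $DQ\in J$, then $Q\in J$.*

We first note a consequence of (R$_t$) and (I$_{t-1}$). By (I$_{t-1}$), we can choose complements $W_j$ to $J$ in $A_j$, successively for $j\le t$, with $W_0=\mathbb R$ and $DW_{j-1}\subset W_j$. Let $\mathbb R[h]$ be the polynomial ring on the symbols $h_i$. Multiplication
$$\mathbb R[h]\otimes W\longrightarrow A \tag{5}$$
is then compatible with $D$ and bijective in degrees at most $t$. It is surjective by induction on degree, and injective by (R$_t$).

*Proof of Theorem 5.* Statement (R$_0$) is trivial, and (I$_t$) is vacuous for $t\le0$. Assume (R$_t$) and (I$_{t-1}$) for all $\Sigma$ and $\Lambda$. We prove (R$_{t+1}$) and (I$_t$). Each relation involves finitely many generators, so we may take $\Lambda$ finite-dimensional. Only finitely many $h_i$ then matter in each degree.

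In Steps 1 and 2, fix $x\in Y$, work in $A'=A(Y\setminus x)$, and write $v=v_x$ and $\mathcal T=D+\mathrm{ad}_v$. Write $K\sim0$ if $\lambda(K)\in J$ for all $\lambda$ annihilating $L_x+\mathfrak k_x$. Call $K$ *standard* if
$$K\equiv cv+\xi\pmod J,\qquad c\in A',\quad \xi\in A'\otimes\mathfrak k_x .$$
A standard field satisfies both $K\sim0$ and $\mathcal TK\sim0$.

**Step 1.** *If $K$ is homogeneous of degree at most $t-1$ and $\mathcal TK\sim0$, then $K$ is standard.*

Apply (5) to $\Sigma\cup\{x\}$ and $\Lambda\oplus L_x^*$. In degrees at most $t$ it gives
$$A'/J\cong\mathbb R[v,Dv,D^2v,\dots]\otimes W, \tag{6}$$
where the coordinates of $v,Dv,\dots$ are independent variables. Grade (6) by the number of these variables in a monomial. The operator $D$ preserves this grading, while $\mathrm{ad}_v$ raises it by one. So the top component of $K$ satisfies $[v,K_{\rm top}]\sim0$.

Expand $K_{\rm top}$ in a homogeneous basis of $\mathbb R[Dv,D^2v,\dots]\otimes W$ and apply Proposition 4 to each coefficient. This gives $K_{\rm top}=cv+\xi$. The expansions of $c$ and $\xi$ are finite. Indeed, for $\lambda$ killing $\mathfrak k_x$ but not $L_x$ we have $\lambda(K_{\rm top})=c\ell_\lambda$, and $\mathfrak k_x$ is finite-dimensional. Subtract $K_{\rm top}$ and repeat.

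**Step 2.** *If $\sum f_i\,\partial_xh_i\equiv0\pmod J$ is a homogeneous relation of degree at most $t$, with $f_i\in A'$, then all $f_i\in J$.*

We show by induction on $k$ that if
$$X=\sum_{j\le k}\sum_\alpha f_{\alpha j}\,\partial_x\ell_\alpha^{(j)}$$
is standard of degree at most $t$, then all $f_{\alpha j}\in J$.

For $k=0$ we have $\sum f_{\alpha0}G\lambda_\alpha\equiv cv+\xi$. Choose $\lambda$ that kills $\mathfrak k_x$ and the $G\lambda_\alpha$ but not $L_x$. Then $c\ell_\lambda\in J$, so $c\in J$ by (6). Lemma 3(a) now gives $f_{\alpha0}\equiv0$ and $\xi\equiv0$.

For $k\geq1$, use (4) and the identity $f\,\mathcal TK=\mathcal T(fK)-(Df)K$ repeatedly. We obtain $X-\mathcal TK\sim0$, where
$$K=\sum_{j<k}\sum_\alpha f'_{\alpha j}\,\partial_x\ell_\alpha^{(j)},\qquad f'_{\alpha,k-1}=f_{\alpha k}.$$
By Step 1, $K$ is standard. The induction hypothesis gives $f_{\alpha k}\in J$, and then applies to the rest of $X$.

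This disposes of the coefficients of the $\partial_x\ell_\alpha^{(j)}$. The remaining relation is $f_Ev+\sum f_a\xi_a\equiv0$. The argument for $k=0$ gives $f_E,f_a\in J$, since a Killing field is determined by its Taylor series.

**Step 3: proof of (R$_{t+1}$).** Take a relation of degree $t+1$ with $r\ge1$, and apply $\partial_x$. We get
$$\sum_{|\gamma|=r-1}h^\gamma\sum_i(\gamma_i+1)f_{\gamma+e_i}\,\partial_xh_i\equiv0\pmod{J^r}.$$
By (R$_t$), each inner sum vanishes modulo $J$. By Step 2, each $f_\beta$ lies in $J$ after restriction to $Y\setminus x$. Every window omits some point $x$, so $f_\beta\in J$.

**Step 4: proof of (I$_t$).** Let $Q\in A_t$, with $t\geq 1$ and $DQ\in J$. Since $f\ell^{(j+1)}=D(f\ell^{(j)})-(Df)\ell^{(j)}$, we may change $Q$ by an element of $J$ so that
$$DQ=f_EE+\sum f_aP_a+\sum f_\alpha\ell_\alpha^{(0)} . \tag{7}$$
Then $\partial_xDQ\sim0$ for every $x\in Y$. By (4) and Step 1,
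$$K_x:=\partial_xQ=c_xv_x+\eta_x+\sum_ih_iF_{i,x}. \tag{8}$$
Here $c_x\in A(Y\setminus x)$, $\eta_x\in A(Y\setminus x)\otimes\mathfrak k_x$, and the $F_{i,x}$ are finitely many fields at $x$.

We compare (8) at two points $x\ne y$, using bilinear maps $V_x\times V_y\to A(Y\setminus\{x,y\})$. Call such a map *elementary* if, modulo $J$, it is a finite sum of products $a(\lambda)b(\nu)$ of linear maps. This class is stable under $D$, $\mathrm{ad}_{v_x}\otimes1$ and $1\otimes\mathrm{ad}_{v_y}$. Call the map *negligible* if, on every window $w$ avoiding $x$ and $y$, each real component of its image in $A_w/J$ has finite rank. Elementary maps are negligible.

Put $B=\partial_y\partial_xQ$. Differentiating (8) shows that $B-c_xG$ is elementary. By symmetry, so is $B-c_yG$. Since $G$ has infinite rank,
$$c_x=c_y\quad\text{in }A_w/J \tag{9}$$
for all such windows.

Next, (3) gives
$$\partial_y\partial_xDQ=(D+\mathrm{ad}_{v_x}\otimes1+1\otimes\mathrm{ad}_{v_y})B-(\mathrm{ad}_{K_x}\otimes1+1\otimes\mathrm{ad}_{K_y})G+B'.$$
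Here $B'$ collects the terms in which the point $a$ is $x$ or $y$ and the point $b$ is neither. On a window, such a term depends on $\lambda_a$ only through finitely many Taylor coefficients of $G\lambda_a$. So $B'$ is negligible.

By (7), the left side is $f_EG$ plus an elementary map. Substituting (8) and (9), we find that
$$(\mathrm{ad}_{\eta_x}\otimes1+1\otimes\mathrm{ad}_{\eta_y})G-(Dc_x-f_E)G$$
is negligible. By Lemma 3(b), $\eta_x$ and $\eta_y$ come from the same global Killing field with coefficients in $A_w/J$.

Now fix any window $w$ in $Y$, and choose $x$ outside it. Let $c$ be the restriction of $c_x$ to $w$. Comparison with a second point outside $w$ gives $\eta_x\equiv\sum p_a\xi_a$ with $p_a\in A_w$. Comparison with each point $y$ of $w$ then gives
$$\partial_yQ\equiv c\,\partial_yE+\sum p_a\,\partial_yP_a\pmod J\quad\text{on }w\setminus y .$$
Let $\nu_{yj}$ be a basis of the subspace chosen at $y$, with dual basis $z_{yj}\in A_w$. Multiplication by $z_{yj}$ factors through $A_{w\setminus y}$. Euler's identity for homogeneous elements gives
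$$tQ=\sum_{y,j}z_{yj}\,\nu_{yj}(\partial_yQ)\equiv2cE+\sum p_aP_a\equiv0\pmod J$$
in $A_w$. Since $w$ was arbitrary, $Q\in J$. ∎

Let $\mathcal U$ be a space of finite tuples of formal power series. Suppose it carries an action $\rho$ of $\bigoplus_{x\in\Sigma}\mathfrak g_x$ in which each output coefficient depends on finitely many input coefficients. Write $A_t\hat\otimes\,\mathcal U$ for such series with coefficients in $A_t$, and put $v=(v_x)_{x\in\Sigma}$.

**Corollary 6.** *The elements $E,P_a$ are algebraically independent in $A$. If $Q\in A_t\hat\otimes\,\mathcal U$ satisfies $DQ+\rho(v)Q=0$, then $Q=\sum_\beta e_\beta\otimes n_\beta$. Here $e_\beta$ runs over the monomials of degree $t$ in $E$ and the $P_a$, and each $n_\beta\in\mathcal U$ is invariant under every $\mathfrak g_x$, $x\in\Sigma$.*

*Proof.* Take $\Lambda=\bigoplus_{x\in\Sigma}L_x^*$. By (5),
$$A=\mathbb R[E,P]\otimes\mathbb R[v,Dv,\dots]\otimes W,$$
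and the kernel of $D$ on $W$ is $\mathbb R$. Decompose $Q=\sum Q_r$ by the number of factors $v,Dv,\dots$. Then $DQ_0=0$ and $DQ_{r+1}=-\rho(v)Q_r$. The first equation puts $Q_0$ in $\mathbb R[E,P]\otimes\mathcal U$.

If $f$ involves a variable $D^jv$, with $j$ maximal, then $Df$ involves $D^{j+1}v$. But $\rho(v)Q_0$ involves no $D^jv$ with $j\geq1$. Hence $Q_1=0$ and $\rho(v)Q_0=0$. Inductively, $Q_r=0$ for all $r\geq1$. Since the coordinates of $v$ are independent, each $n_\beta$ is killed by every $L_x$.

Finally, $L_x$ generates a dense subalgebra of $\mathfrak g_x$. Indeed, its linear leading terms generate $\mathfrak{sl}_n$. The divergence-free homogeneous polynomial fields of any given degree form an irreducible $\mathfrak{sl}_n$-module, which contains a nonzero harmonic gradient. ∎

## 5. The Darboux argument

This is the fluid analogue of the main lemma of [ES].

**Lemma 7.** *Let $U$ be a ball. For $m$ compactly supported in $U$, let $C(m)$ be the integral of a homogeneous differential polynomial in $m$ of degree $r\geq2$, with smooth coefficients. Suppose $C$ is invariant under adding exact forms and under flows of compactly supported divergence-free fields. Then $C$ is a multiple of $C_r$, and is zero if there is no $C_r$ of that degree.*

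*Proof.* Write $dC(m)[m']=\int m'(X)\,\mu$. The vector field $X$ is a differential polynomial of degree $r-1$ in $\omega=dm$, and it determines $C$.

The flows in the statement act transitively on $U$. They also realize every finite jet of a volume-preserving germ fixing a point, because these jet groups are connected. So $X$ is equivariant under all volume-preserving germs in $U$.

*Case $n=2q+1$.* Where $\omega$ has rank $2q$, Darboux's theorem gives coordinates with $\omega=\sum dx_i\wedge dy_i$ and $\mu=\omega^q\wedge dz$. All such germs are equivalent, and the value of $X$ at the origin is fixed by $Sp(2q)$. Hence $i_X\mu=c\,\omega^q$ with one constant $c$. By density this holds for all jets. So $C$ is a multiple of the helicity.

*Case $n=2q$.* Write $\omega^q=f\mu$, and consider a point where $f>0$ and $df\ne0$. There are Darboux coordinates in which $f-f(0)$ is one of the coordinates. So such germs are classified by the value $f(0)$. The linear symplectic maps preserving that coordinate fix only the multiples of its Hamiltonian vector. Therefore
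$$i_X\mu=a(f)\,df\wedge\omega^{q-1}$$
for some function $a$ on $(0,\infty)$. Homogeneity gives $a(f)=cf^{r/q-2}$.

In coordinates where $\mu$ is standard, take $\omega=x_1\,dx_1\wedge dy_1+\sum_{i\ge2}dx_i\wedge dy_i$. Then $f$ is a nonzero multiple of $x_1$, and $df\wedge\omega^{q-1}$ is a nonzero constant form. Since $X$ is smooth across $x_1=0$, either $c=0$ or $r=jq$ with an integer $j\ge2$. The formula for $X$ is then polynomial, so it holds for all jets. It says that $C$ is a multiple of $C_{jq}$. ∎

## 6. Proof of Theorem 1

Homogeneous components of first integrals are first integrals. So let $F\ne0$ be homogeneous of degree $p\geq1$, with kernel $\Phi$. Polarizing (1) gives
$$\sum_{a\ne b}\Phi\bigl(\mathcal L_{\Pi m_a}m_b,\ (m_c)_{c\ne a,b}\bigr)=0\quad\text{for all }m_0,\dots,m_p. \tag{10}$$

Let $k$ be the largest number of distinct coordinates of a point of $\operatorname{supp}\Phi\subset M^p$. We will lower $k$ by subtracting a polynomial in the classical integrals.

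Consider a stratum $Z\subset M^p$ of points with exactly $k$ distinct coordinates. Say it has $s$ clusters of equal coordinates, of sizes $r_1,\dots,r_s\ge2$, and $t=k-s$ single coordinates. Write $z$ for the variables in the clusters, $\Sigma=(x_1,\dots,x_s)$ for the positions of the clusters, and $y_1,\dots,y_t$ for the other variables. By maximality of $k$, near each point of $Z$ the distribution $\Phi$ is supported on $Z$.

Apply (10) to forms supported in disjoint small neighbourhoods of $k+1$ points $x_1,\dots,x_s,y_0,\dots,y_t$. Take $r_i$ forms near $x_i$ and one near each $y_j$. If $m_a$ belongs to a cluster, the remaining arguments still occupy $k+1$ neighbourhoods, so the term vanishes. What remains is
$$\sum_{a=0}^t\mathcal L_{G(\cdot,\,y_a)}\,\Phi(z,y_0,\dots,\widehat{y_a},\dots,y_t)=0, \tag{11}$$
where the Lie derivative acts in all $p$ variables of $\Phi$.

**Step 1: along $Z$, the wave front set of $\Phi$ is conormal to $Z$.**

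Let $\theta$ be a covector at a point $(z,y_1,\dots,y_t)\in Z$. For each of its $k$ distinct coordinates $x$, let $\theta_x$ be the sum of the components of $\theta$ at $x$. Suppose $\theta$ is not conormal, so that some $\theta_x\ne0$.

By Lemma 3(a), the field $\gamma(y)=\sum_{\theta_x\neq0}\theta_xG(x,y)$ is not identically zero. Choose $2t+1$ further distinct points $y_{t+1},\dots,y_{3t+1}$ at which it is nonzero.

For the $t$-element subsets $S\subset\{1,\dots,3t+1\}$, regard $\Phi_S=\Phi(z,y_S)$ as distributions in all the variables. They satisfy a first-order system: equation (11) for each $(t+1)$-element subset, together with $\partial\Phi_S/\partial y_j=0$ for $j\notin S$. We show that its principal symbol at $(\theta,0)$ is injective.

Let $(\phi_S)$ be in the kernel of the symbol, and put $T=\{j\le t:\theta_{y_j}\ne0\}$. The second set of equations gives $\phi_S=0$ unless $S\supset T$. The first set gives
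$$\sum_{a\in S'\setminus T}\gamma(y_a)\otimes\phi_{S'\setminus a}=0\qquad(S'\supset T,\ |S'|=t+1).$$
This is multiplication by $\sum_a\gamma(y_a)$ in the square-free algebra $\bigotimes_{a\notin T}(\mathbb R\oplus T_{y_a}M)$, in degree $t-|T|\le t$.

At least $2t+1$ of the $\gamma(y_a)$ are nonzero. Choose complements to these vectors. The map then becomes a direct sum of multiplications by $w_1+\dots+w_N$ on algebras $\mathbb R[w_1,\dots,w_N]/(w_i^2)$, in degrees less than $N/2$. These are injective, being the $\mathfrak{sl}_2$ raising operator on negative weight spaces of $(\mathbb R^2)^{\otimes N}$.

By microlocal elliptic regularity [H, §8.3], $\theta\notin WF(\Phi)$.

Near a point of $Z$, the distribution $\Phi$ is a finite sum of transversal derivatives of $\delta_Z$ with distributional coefficients [H, Thm. 2.3.5]. These coefficients are transversal pushforwards of monomials times $\Phi$. Since the wave front set is conormal, they are smooth [H, §8.2].

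**Step 2: the germ of $\Phi$ along $Z$.**

Fix $\Sigma$ and take Taylor series of the smooth coefficients. This gives an element $Q\in A_t(M\setminus\Sigma)\hat\otimes\,\mathcal U$. Here $\mathcal U$ is the space of sums of transversal derivatives of the delta function of the cluster diagonal, with formal coefficients at $\Sigma$. If $s=0$, then $\mathcal U=\mathbb R$. Formal vector fields at the $x_i$ act on $\mathcal U$ by Lie derivative, and (11) says
$$DQ+\rho(v)Q=0 .$$

To apply Corollary 6 we need the transversal order to be bounded independently of the $y_j$. This is clear for closed $M$, where $\Phi$ has finite order. For $M=\mathbb R^n$ we argue as follows.

Let $\Sigma$ vary in a small open set, and let $U_0$ be a ball away from it. There is a bound $N_0$ for the order when all $y_j\in U_0$. Let $\Phi'$ be the class of $\Phi$ modulo terms of order at most $N_0$. Vector fields act tangentially to the cluster diagonal and do not raise the transversal order, so $\Phi'$ also satisfies (11). Suppose inductively that $\Phi'$ vanishes whenever at least $j+1$ of the single points lie in $U_0$. Apply (11) with $j+1$ of the points $y_a$ in $U_0$. Only the terms indexed by those points survive.

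Fix the other $t-j$ single points. The surviving equation has the form $\rho'(v)Q'=0$. Here $Q'$ is the Taylor series of $\Phi'$ at $\Sigma$ and these points, its coefficients are degree-$j$ kernels on $U_0$, and $v$ is the flow induced by the points of $U_0$. We may shrink $U_0$ around any given $j$ points to avoid the fixed ones.

This equation holds identically in the positions of the other $t-j$ points, and it is a system of finite type in those positions. To see this, fix $j$ points of $U_0$ and finitely many further ones, and take as unknowns the values of $\Phi'$ on their $j$-element subsets. Choose the further points so that, for every nonzero complex covector $\theta$ at a given configuration of $\Sigma$ and the other points, $\gamma$ is nonzero at $2j+1$ of them. This is possible by Lemma 3(a): take $2j+1$ disjoint finite sets, on each of which $\theta\mapsto\gamma$ is injective. For the coefficients of highest transversal order, the symbol is the multiplication map of Step 1, so it is injective. The system has analytic coefficients, so its solutions are analytic [H, §8.6].

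The same applies successively to the lower-order coefficients, with analytic right sides. Thus $\Phi'$ is analytic in the other $t-j$ positions, whose configuration space is connected. It vanishes when one of them lies in $U_0$, so it vanishes identically. Descending on $j$ gives $\Phi'=0$.

So in all cases we may take $\mathcal U$ of bounded transversal order. Corollary 6 gives $Q=\sum e_\beta\otimes n_\beta(\Sigma)$ with invariant $n_\beta(\Sigma)$.

The $e_\beta$ are linearly independent smooth kernels in the $y_j$. Choose dual functionals that are finite combinations of jet evaluations at configurations avoiding $\Sigma$. Applying them to $\Phi$ produces distributions $\Psi_\beta(z)$ with smooth coefficients, whose Taylor series at all nearby $\Sigma$ are the $n_\beta(\Sigma)$. Thus $\Phi=\sum e_\beta(y)\Psi_\beta(z)$ near these points of $Z$.

In each cluster separately, $\Psi_\beta$ is symmetric, vanishes on exact arguments, and is invariant under divergence-free fields. Applying Lemma 7 to one cluster at a time gives
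$$\Phi=\sum_\beta a_\beta\;e_\beta\otimes C_{r_1}\otimes\dots\otimes C_{r_s}\quad\text{near }Z. \tag{12}$$
Here $C_r$ also denotes its kernel, and is zero if there is no such generator. The numbers $a_\beta$ are locally constant in $\Sigma$. They are constant because the configuration space of $s$ points in $M$ is connected.

**Step 3: subtraction.**

The kernel of the functional $e_\beta C_{r_1}\cdots C_{r_s}$ is supported on points with at most $k$ distinct coordinates. At a point with exactly $k$, its germ vanishes unless the cluster sizes are $r_1,\dots,r_s$. In that case it is a fixed positive multiple of the corresponding term of (12).

Subtracting a linear combination of these functionals, for each choice of cluster sizes, therefore lowers $k$. After finitely many steps the kernel is zero. So $F$ is a polynomial in the classical integrals.

For freeness, take a nontrivial homogeneous combination of monomials in the generators, and look at those with the largest value of $s+t$. By the same description and Corollary 6, their germs on the corresponding strata are linearly independent. So the combination is nonzero. ∎
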